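\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cP{\mathcal P}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\cV{\mathcal V}
\newcommand\cW{\mathcal W}
\newcommand\fd{\mathfrak d}
\newcommand\sT{\mathsf T}
\newcommand\one{\mathbf 1}
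\newcommand\term[1]{\textbf{#1}}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Out{Out}
\DeclareMathOperator\Irr{Irr}
\DeclareMathOperator\Jac{Jac}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\str{str}

\title[Local systems with a reductive structure group]
{On the number of $\ell$-adic local systems on a curve
with a given reductive structure group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U$ be a smooth curve over $\F_q$, and $G$ a connected reductive group
over $\overline\Q_\ell$. We count the irreducible $G$-local systems on
$U\otimes\overline\F_q$ that have prescribed local monodromy and are fixed by
the $m$th power of Frobenius. We prove that their number is
$\sum_i a_i\alpha_i^m$ for all $m\ge1$, with $a_i\in\Z$ and with $q$-Weil
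integers $\alpha_i$. This is the analogue, for every reductive group, of a
counting law conjectured by Deligne for $\GL_n$. The same law holds for the
local systems with any prescribed reductive monodromy group, connected or not.
There is no restriction on the characteristic. Tame local monodromy is
prescribed up to conjugacy in $G$, and wild local monodromy up to isomorphism
in every representation of $G$. The proof uses test functions defined
independently of the ground field, and no automorphic forms other than those
on general linear groups.
\end{abstract}

\maketitle

\section*{Introduction}

Over the last four decades, evidence has accumulated that the $\ell$-adic
local systems on a curve over a finite field can be counted as though they
were the points of a variety. Here we establish such a counting law for local
systems with an arbitrary reductive structure group.

Say that a function of $m\ge1$ is \emph{of Lefschetz type} if it has the form
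$\sum a_i\alpha_i^m$, with finitely many integers $a_i$ and $q$-Weil integers
$\alpha_i$. Drinfeld \cite{Dr} found that the number of irreducible rank-two
local systems on a projective curve that are fixed by the $m$th power of
Frobenius is such a function. Deligne \cite[2.15]{De} conjectured the same in
every rank, with prescribed tame local monodromy; see also Kontsevich
\cite{Ko}. Cases were proved by Deligne and Flicker \cite{DF}, by Arinkin (see
\cite{De}), and by H.~Yu, who treated unramified local systems of any rank
\cite{Yu1}, tame ones of rank two \cite{Yu2}, and generic tame ones
\cite{Yu3}. All of this concerns $\GL_n$. For other groups, Yu \cite{Yu4}
related sums of automorphic multiplicities to Hitchin moduli spaces, under
genericity hypotheses. We know of no published result that counts the
$G$-local systems themselves for a general $G$.

We prove that the number of irreducible $G$-local systems with prescribed
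local monodromy is of Lefschetz type for every connected reductive $G$, the
exceptional groups included. So is the number of those whose monodromy group
is a given reductive subgroup of $G$. See Theorem~\ref{thm:main}.
Corollary~\ref{cor:jac} gives the analogue of Deligne's conjecture
\cite[6.3]{De} on divisibility by the order of the Jacobian.

There are three obstacles. First, we have no multiplicity formula at our
disposal that would convert the problem into a count of automorphic forms on
the group dual to $G$. Second, a $G$-local system need not be determined by
the linear local systems associated to it \cite{La}, so an embedding of $G$
in $\GL_n$ loses information. Third, infinitely many conjugacy classes of
monodromy groups can occur.

We take the theme of field independence from Cluckers, Cunningham, Gordon and Spice
\cite{CCGS}. In their study of $p$-adic characters, an individual
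representation cannot be followed as the field varies. They therefore work
with test functions that have a field-independent description, whose
integrals are constructible. We work in a similar spirit with the fields
$\F_{q^m}(U)$. Our test functions
are unramified Hecke operators with sheaf-theoretic coefficients. We show that
they approximate the characteristic function of the part of the spectrum with
prescribed monodromy, to within any power of $q^{-m}$. Since the number to be
computed is an integer, a theorem of \'E.~Borel turns the resulting
approximate formula into an exact one.

We carry this out equivariantly for a finite group of symmetries
(Theorem~\ref{thm:linear}), and that is what gives access to a general $G$.
In Section~\ref{sec:param} we divide the $G$-local systems into finitely many
families. Up to a finite group, each family consists of pairs: a Zariski-dense
local system for a simply connected group, and a local system with finite
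monodromy. We encode the former faithfully by linear local systems on a
disconnected cover of $U$, and count the latter by abelian varieties.
Equivariance keeps the coefficients $a_i$ integral when we pass to the
quotient.

Several ingredients have precedents. Hecke operators were used to remove
Eisenstein series in \cite{LV,YZ,BLZZ}, and by Cai and Xu \cite{CX} over a
fixed function field. Sorting automorphic forms by the poles of their
$L$-functions is Langlands's proposal \cite{BE}. The recognition of a group
from its invariants goes back to Larsen and Pink \cite{LP}; we use the results
of \cite{KLV,AYY}. The use of Borel's theorem follows Dwork \cite{Dw}.

\tableofcontents

\section{Preliminaries}

Let $k=\F_q$ have characteristic $p$, and let $k_m\subset\bar k$ be its
extension of degree $m$. We fix a prime $\ell\ne p$ and an isomorphism
$\iota:\overline\Q_\ell\to\C$, by which we identify the two fields. A
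$q$-Weil number is an algebraic number all of whose conjugates have absolute
value $q^{i/2}$, for one $i\in\Z$. The words \emph{pure}, \emph{mixed} and
\emph{$\iota$-pure} are used as in \cite{WII}.

\subsection{Frobenius with finite symmetries}

A \term{graded group} is a group $W$ with a non-zero homomorphism
$\deg:W\to\Z$ whose kernel $W^0$ is finite. Write $W^+$ for the set of
elements of positive degree, and put $Q=q^{\deg w}$ for $w\in W^+$. Some power
of each $w\in W^+$ is central, and it generates a subgroup of finite index.
All $O$-estimates are uniform in $w\in W^+$.

A \term{$W$-variety} is a reduced quasi-projective $\bar k$-scheme $B$ with a
semilinear action of $W$, such that each $w\in W^+$ is the geometric Frobenius
of a model $B_w$ over $k_{\deg w}$. The set of rational points of $B_w$ is
denoted by $B^w$. A \term{$W$-sheaf} is an equivariant constructible
$\overline\Q_\ell$-sheaf; it gives a Weil sheaf on each $B_w$.

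Let $\cR(W)$ be the ring of functions on $W^+$ that are virtual characters of
finite-dimensional representations in which each $w\in W^+$ has $Q$-Weil
numbers as eigenvalues. By Grothendieck's trace formula and
\cite[3.3.1]{WII}, for every mixed $W$-sheaf $\cA$ on $B$,
\begin{equation}\label{eq:GL}
\Bigl(w\mapsto\sum_{b\in B^w}\tr(w\mid\cA_b)\Bigr)\in\cR(W).
\end{equation}
Let $\widehat\cR(W)$ consist of the functions that, for every $A>0$, are
within $O(Q^{-A})$ of an element of $\cR(W)$. It is a ring. If $f\in\cR(W)$
has no zeros and $f=Q^d(1+O(Q^{-1/2}))$ with $d\in\Z$, then the geometric
series shows that $1/f\in\widehat\cR(W)$.

\begin{definition}
A $W$-set $S$ is \term{admissible} if $S^w$ is finite for all $w\in W^+$, and
$w\mapsto|S^w|$ lies in $\widehat\cR(W)$. A point is \term{periodic} if some
element of $W^+$ fixes it. Admissibility depends only on the periodic points.
\end{definition}

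\begin{lemma}\label{lem:adm}
Finite $W$-sets are admissible. Admissibility is preserved by products,
removal of an admissible subset, and restriction along degree-preserving
homomorphisms. Moreover:
\begin{enumerate}
\item If $W$ permutes the parts of a finite partition of $S$, and each part is
admissible for its stabilizer, then $S$ is admissible.
\item If $S$ is admissible and $\Delta\subset W$ is a finite normal subgroup,
then $S/\Delta$ is an admissible $W/\Delta$-set.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertions are clear. In (1), the fixed-point function is a sum of
induced class functions. In (2), it is
$|\Delta|^{-1}\sum_{\delta\in\Delta}|S^{\delta w}|$, and on characters this
average is the passage to $\Delta$-invariants.
\end{proof}

\begin{lemma}\label{lem:borel}
Let $f\in\widehat\cR(\Z)$ take values in $d^{-1}\Z$, for an integer $d\ge1$.
Then $f(m)$ agrees for all large $m$ with a function of Lefschetz type. If $f$
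is the fixed-point function of a $\Z$-set, then they agree for all $m\ge1$.
\end{lemma}

\begin{proof}
Write $f(m)=\sum b_j\beta_j^m+O(q^{-m})$, with $b_j\in\Z$ and distinct Weil
numbers $\beta_j$. Then $\sum d f(m)t^m$ has integer coefficients and is
meromorphic for $|t|<q$. By Borel's theorem \cite{Bo}, an integral power
series that is meromorphic on a disc of radius greater than $1$ is rational.
By Fatou's lemma, its reciprocal poles $\alpha$ are algebraic integers. So
$f(m)=\sum_\alpha P_\alpha(m)\alpha^m$ for large $m$, where the $P_\alpha$ are
polynomials and the set of pairs $(\alpha,P_\alpha)$ is Galois stable. Each
$\alpha$ has a conjugate $\alpha'$ with $|\alpha'|\ge1$. Comparing poles gives
$\alpha'=\beta_j$ and $P_{\alpha'}=b_j$ for some $j$. Hence
$g(m)=\sum P_\alpha\alpha^m$ is of Lefschetz type, and is integer valued.

Suppose that $f$ counts fixed points, and let $r$ be prime. A group of order
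$r$ acts on the fixed points of $mr$, and its fixed points are those of $m$.
So $f(mr)\equiv f(m)\pmod r$. Also $g(mr)\equiv g(m)^r\equiv g(m)\pmod r$.
Thus every large prime divides $f(m)-g(m)$.
\end{proof}

\subsection{Recognizing a simply connected group}

We use two known results.
\begin{itemize}
\item \cite{KLV} If $D$ is a connected reductive complex group and $H$ is any
group, then a homomorphism from the semiring of representations of $D$ to that
of $H$ that takes irreducibles to irreducibles comes from a homomorphism
$H\to D$.
\item \cite[Theorem 1.2]{AYY} Given closed subgroups $K_j$ of a compact Lie
group, there is a closed subgroup $K$ such that, after passing to a
subsequence and conjugating, $[K^\circ,K^\circ]\subset K_j\subset K$, and
$\dim V^{K_j}\to\dim V^K$ for every representation $V$ of the ambient group.
\end{itemize}

\begin{lemma}\label{lem:recog}
Let $D$ be semisimple and simply connected. Let $\Lambda$ be a finite set of
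dominant weights containing the fundamental ones, and embed $D$ in
$\GL_\Lambda=\prod_{\lambda\in\Lambda}\GL(V_\lambda)$. There are finitely many
representations $V$ of $\GL_\Lambda$ such that a reductive subgroup
$H\subset\GL_\Lambda$ with $\dim V^H=\dim V^D$ for these $V$ is conjugate to
$D$.
\end{lemma}

\begin{proof}
Suppose first that equality holds for all $V$. Then the inner products of
characters of $H$ and of $D$ induce the same form on the representation ring
$R(\GL_\Lambda)$. Its radical is the kernel of restriction to either group.
Restriction to $D$ is surjective, so we obtain an isometric ring homomorphism
$R(D)\to R(H)$. It preserves dimensions, hence irreducibility, and takes
$V_\lambda$ to $V_\lambda|_H$. By \cite{KLV}, $H$ is conjugate to a subgroup
of $D$. That subgroup has the same invariants as $D$ in $\C[\GL_\Lambda]$, so
it is $D$.

If no finite set sufficed, there would be subgroups $H_j$, none conjugate to
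$D$, with $\dim V^{H_j}\to\dim V^D$ for all $V$. Apply \cite{AYY} to their
compact forms. By the first paragraph, the limit $K$ is a compact form of a
conjugate of $D$. So $K=[K^\circ,K^\circ]$ and $K_j=K$, a contradiction.
\end{proof}

\section{Local systems with prescribed monodromy}

\subsection{The local systems we consider}

Let $U_0$ be a smooth, geometrically connected curve over $k$. From now on,
$U$ denotes $U_0\otimes\bar k$, and $X$ its smooth compactification. Put
$\Pi=\pi_1(U)$, and let $\cW$ be the Weil group of $U_0$, so that
$\cW/\Pi=\Z$. For $y\in X\setminus U$, let $I_y$ be the inertia group. For
$\Pi'\subset\Pi$, we write $I_y\cap\Pi'$ for the preimage of $\Pi'$ in $I_y$.

Let $G$ be a connected reductive group over $\overline\Q_\ell$. A
\term{$G$-local system} is a conjugacy class of continuous homomorphisms
$\sigma:\Pi\to G(\overline\Q_\ell)$. Its \term{monodromy group} is the Zariski
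closure of the image. It is \term{semisimple} if that group is reductive, and
\term{irreducible} if, in addition, $Z_G(\sigma)^\circ$ is central in $G$.
Irreducibility means that the image lies in no proper parabolic subgroup. The
Frobenius generator $\varphi$ of $\cW/\Pi$ permutes the $G$-local systems.

\begin{definition}
Let $R=(R_y)_{y\in X\setminus U}$ be a family of continuous quasi-unipotent
homomorphisms $R_y:I_y\to G(\overline\Q_\ell)$, stable up to conjugacy under
Frobenius. We say that $\sigma$ has \term{type $R$} if
$V\circ\sigma|_{I_y}\cong V\circ R_y$ for all $y$ and all algebraic
representations $V$ of $G$.
\end{definition}

By Grothendieck's theorem, a periodic local system has quasi-unipotent local
monodromy, so that condition costs nothing.

\begin{remark}\label{rem:tame}
If $R_y$ is tame, then the condition at $y$ says exactly that $\sigma|_{I_y}$
is conjugate to $R_y$ in $G$. Indeed, it makes $\sigma|_{I_y}$ tame. Let $su$
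and $s'u'$ be the Jordan decompositions of the two images of a generator of
tame inertia; $s$ and $s'$ have finite order. Extend $u$ and $u'$ to
homomorphisms $\theta,\theta'$ from $\SL_2$ that commute with $s,s'$
respectively. With $d=\operatorname{diag}(2,1/2)$, the semisimple elements
$s\theta(d)$ and $s'\theta'(d)$ have the same trace in every representation,
so we may assume that they are equal. Then $s=s'$, and $\theta=\theta'$ on the
diagonal torus. By Malcev's theorem on $\mathfrak{sl}_2$-triples, $\theta$ and
$\theta'$ are conjugate in $Z_G(s)$.
\end{remark}

\subsection{Tests}

Let $W$ be a graded group and $Y$ a smooth affine $W$-curve, possibly
disconnected. Let $n$ be a $W$-invariant, locally constant function from $Y$
to the positive integers. Write $\Irr(Y)$ for the $W$-set of isomorphism
classes of lisse sheaves of rank $n$ on $Y$ that are irreducible on each
component.

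\begin{definition}
A \term{test} consists of a Galois \'etale cover $\tilde C\to C$ of connected
curves, with finite group $\Gamma$; finite \'etale maps $f_j:\tilde C\to Y$,
indexed by a finite $\Gamma$-set, with $f_{\gamma j}\circ\gamma=f_j$; and an
algebraic representation $V$ of $(\prod_j\GL_{n\circ f_j})\rtimes\Gamma$.
Applying $V$ to the sheaves $f_j^*F$ gives a $\Gamma$-equivariant sheaf, which
descends to a sheaf $V(F)$ on $C$. The \term{value} of the test at $F$ is
$\dim H^0(C,V(F))$.
\end{definition}

No compatibility with $W$ is required of a test.

\subsection{Counting local systems: the statements}

\begin{theorem}\label{thm:main}
Let $U_0$, $G$ and $R$ be as above. Let $\cS$ be the set of $G$-local systems
of type $R$ that satisfy one of the following conditions:
\begin{enumerate}
\item[(a)] they are semisimple;
\item[(b)] they are irreducible;
\item[(c)] their monodromy group is conjugate to a given reductive subgroup
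$H\subset G$, not necessarily connected.
\end{enumerate}
In each of the three cases, there are finitely many integers $a_i$ and
$q$-Weil integers $\alpha_i$ such that
\[
|\cS^{\varphi^m}|=\sum_i a_i\alpha_i^m\qquad\text{for all }m\ge1.
\]
In particular, $\exp\sum_m|\cS^{\varphi^m}|t^m/m$ is a rational function.
\end{theorem}

\begin{corollary}\label{cor:jac}
In case \textup{(b)}, the function
$m\mapsto|\cS^{\varphi^m}|\big/|\Jac(X)(k_m)|^{\dim Z(G)}$ is also of
Lefschetz type.
\end{corollary}

The analytic input is the following equivariant statement.

\begin{theorem}\label{thm:linear}
Let $S\subset\Irr(Y)$ be defined by prescribing the isomorphism class of the
local monodromy at each point at infinity, and the values of finitely many
tests. If $S$ is $W$-stable, then it is admissible.
\end{theorem}

We prove Theorem~\ref{thm:linear} in Section~\ref{sub:linear}, and the other
two statements in Section~\ref{sub:main}.

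\section{Test functions independent of the field}

Fix $S$ as in Theorem~\ref{thm:linear}. We may assume that some $F_0\in S$ is
fixed by a central element $z\in W^+$, and we replace $z$ by a power whenever
convenient. Let $\bar Y$ be the smooth compactification of $Y$. The members of
$S$ have a common Artin conductor $\fd$, which is a $W$-invariant divisor on
$\bar Y$.

\subsection{Automorphic forms}

We need the following facts about $\GL_r$ over the function field of a
connected curve.
\begin{enumerate}
\item[(A1)] Unitary cuspidal representations unramified on the curve
correspond bijectively to irreducible lisse Weil sheaves of rank $r$ that are
$\iota$-pure of weight $0$. Satake parameters match Frobenius eigenvalues, and
conductors match. An irreducible lisse sheaf whose determinant has finite
order is pure of weight $0$ \cite[VI.9, VII.5, VII.6]{Laf}.
\item[(A2)] Cuspidal representations are generic and have multiplicity one
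\cite{Sh}. Let $K_1(\fd)$ be the group of integral adelic matrices with last
row congruent to $(0,\dots,0,1)$ modulo $\fd$. A cuspidal representation has a
non-zero $K_1(\fd)$-fixed vector if and only if its conductor is at most
$\fd$. In case of equality, the vector is unique up to a scalar \cite{JPSS}.
\item[(A3)] The orthogonal complement of the cusp forms in $L^2$ is a direct
integral of subquotients of representations induced from proper Levi
subgroups. The inducing factors are the $\pi_i|\det|^j$, with $\pi_i$ unitary
cuspidal and $j=\frac{r_i-1}2,\frac{r_i-3}2,\dots,\frac{1-r_i}2$ for some
$r_i\ge1$ \cite{MW1,MW2}.
\end{enumerate}

For $w\in W^+$, the ring $K_w$ of rational functions on $Y_w$ is a product of
global fields. Put
\[
\cH_w=L^2\bigl(\GL_n(K_w)\backslash\GL_n(\mathbb A_{K_w})/K_1(\fd)\bigr).
\]
This is a tensor product over the components of $Y_w$. The double cosets
classify pairs $(\cE,e)$, where $\cE$ is a vector bundle of rank $n$ on
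$\bar Y_w$ and $e:\cE\to\mathcal O_\fd$ is a surjection. Let $g$ bound the
genera of the components of $\bar Y$. Let $\Omega_w$ be the finite set of
pairs for which, on each geometric component, $\cE$ has degree $0$ and its
Harder--Narasimhan slopes have absolute value at most
$(2g+\deg\fd)\max n$.

Let $\Sigma_w$ be the set of Weil sheaves of rank $n$ on $Y_w$ that have, on
each component, the form $\bigoplus_{i,j}\cF_i(j)$. Here $j$ ranges as in
(A3), and $\cF_i$ is irreducible, $\iota$-pure of weight $0$, and of conductor
at most $\fd$. The Frobenius eigenvalues of such a sheaf are stable under
$\alpha\mapsto\bar\alpha^{-1}$. By a \emph{Hecke operator} we mean an element
$\sT$ of the spherical Hecke algebra at the closed points of $Y_w$. It has an
eigenvalue $\sT(\cF)$ for each $\cF\in\Sigma_w$. Let
$\Theta^S_w\subset\Sigma_w$ consist of the sheaves whose pullback to $Y$ lies
in $S$.

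\begin{proposition}\label{prop:spectral}
The set $S^w$ is finite, and every Hecke operator $\sT$ satisfies
\[
\bigl|\tr(\one_{\Omega_w}\sT\one_{\Omega_w})-|S^w|\bigr|
\le|\Omega_w|\,\sup_{\Sigma_w}\bigl|\sT-\one_{\Theta^S_w}\bigr|.
\]
\end{proposition}

\begin{proof}
Suppose that an induced representation in (A3) has a $K_1(\fd)$-fixed vector.
By the Iwasawa decomposition, the inducing representation has a vector fixed
by the integral points of the Levi subgroup that fix some row vector modulo
$\fd$. That group contains a product of conjugates of groups $K_1(\fd)$. So
each $\pi_i$ has conductor at most $\fd$. It follows that $\cH_w$ is a direct
integral of Hecke eigenspaces indexed by elements of $\Sigma_w$. Let $P$ be
the projection on the part indexed by $\Theta_w^S$, which is cuspidal. Then
$\|\sT-P\|$ is at most the supremum in the statement. It remains to show that
$\tr(\one_{\Omega_w}P\one_{\Omega_w})=|S^w|$.

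By (A1), each element of $S^w$ gives, on each component of $Y_w$, one class of
cuspidal representations $\pi$ modulo the twists by $\zeta^{\deg}$,
$|\zeta|=1$. These twists are pairwise non-isomorphic, because the sheaf is
geometrically irreducible. By (A2), the corresponding space has as an
orthogonal basis the non-zero restrictions of one new vector $\phi$ to the
various degrees. The restriction to degree $0$ is non-zero. Indeed,
$\sum_{\zeta^n=1}\zeta^{\deg}\phi\ne0$, so $\phi$ is non-zero in some degree
divisible by $n$, and we may translate by the centre.

This restriction is supported on $\Omega_w$, by the usual argument of Harder.
A bundle of degree $0$ outside $\Omega_w$ has a step $\cE'$ of its
Harder--Narasimhan filtration at which the slope drops by more than
$2g-2+\deg\fd$. Then $\operatorname{Ext}^1(\cE/\cE',\cE'(-\fd))=0$. So the
value of $\phi$ at $(\cE,e)$ equals a value of its constant term along the
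corresponding parabolic subgroup, which is $0$.

Thus each element of $S^w$ contributes $1$ to the trace. The trace is at most
$|\Omega_w|$, so $S^w$ is finite.
\end{proof}

\subsection{A constructible family of Hecke operators}

Let $\Sigma$ be the set of pairs $(w,\cF)$ with $w\in W^+$ and
$\cF\in\Sigma_w$.

\begin{definition}
A \term{construction} on a $W$-variety $B$ consists of a finite stratification
by $W$-stable subvarieties and, on each stratum $B'$, the following data:
\begin{itemize}
\item a $W$-stable closed subscheme $J\subset B'\times Y$, finite \'etale over
$B'$;
\item a lisse $W$-sheaf $\cV$, pure of weight $0$;
\item an algebraic action of $\prod_{y\in J_b}\GL_{n(y)}$ on each stalk
$\cV_b$, compatible with $W$ and with parallel transport.
\end{itemize}
For $(w,\cF)\in\Sigma$, twisting $\cV_b$ by the frames of the $\cF_y$,
$y\in J_b$, gives a Weil sheaf $\cV(\cF)$ on each stratum. Put
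\[
h_\cV(w,\cF)=\sum_{b\in B^w}\tr\bigl(w\mid\cV(\cF)_b\bigr).
\]
Let $\cM$ be the ring of functions on $\Sigma$ generated over $\Z$ by all the
$h_\cV$ and by $Q^{\pm1}$.
\end{definition}

Each element of $\cM$ is $O(Q^c)$ for some $c$. The dual construction gives
the complex conjugate of $h_\cV$, so $\cM$ is stable under conjugation.

\emph{Every coefficient of the $L$-function $L(B_w,\cV(\cF),t)$ lies in
$\cM$.} Indeed, the coefficient of $t^r$ is the sum, over the $w$-fixed
effective cycles $\sum r_ib_i$ of degree $r$, of the trace of $w$ on
$\bigotimes_i\Sym^{r_i}\cV(\cF)_{b_i}$. These cycles are parameterized by a
finite union of configuration spaces. On it, the sets $\bigcup_iJ_{b_i}$ and
the spaces $\bigotimes_i\Sym^{r_i}\cV_{b_i}$ form a construction, once we
stratify according to the coincidences among the points of the $J_{b_i}$.

\begin{proposition}\label{prop:geometric}
For each $h\in\cM$ there are Hecke operators $\sT_w$ such that
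$\sT_w(\cF)=h(w,\cF)$, and such that
$w\mapsto\tr(\one_{\Omega_w}\sT_w\one_{\Omega_w})$ lies in $\widehat\cR(W)$.
Also, $|\Omega_w|=O(Q^c)$ for some $c$.
\end{proposition}

\begin{proof}
Consider first $h_\cV$. Decompose $\cV_b$ into isotypic parts, indexed by the
labellings $\lambda$ of $J_b$ by dominant weights. The labellings that occur
form a finite \'etale cover of each stratum, and the multiplicity spaces form
a pure $W$-sheaf on it. For a $w$-fixed labelling, the trace of $w$ on
$\bigotimes_yV_{\lambda(y)}(\cF_y)$ is a product over the closed points
$x\in J_b/\langle w\rangle$. The factor at $x$ is the character of
$V_{\lambda(x)}$ at the Frobenius of $x$.

Under the Satake isomorphism, this character is a finite sum
$\sum_\mu\kappa_{\lambda\mu}(q_x^{1/2})\sT_{\mu,x}$. Here $\sT_{\mu,x}$ sums
over the modifications of type $\mu$ at $x$, and the
$\kappa_{\lambda\mu}\in\Z[v^{\pm1}]$ do not depend on the local field
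\cite[III.2, V.3]{Mac}. Write $\kappa_{\lambda\mu}$ as the supertrace of
Frobenius on a $\Z/2$-graded sum $K_{\lambda\mu}$ of half-integral Tate
twists. With the Koszul sign rule,
\[
\prod_x\kappa_{\lambda(x)\mu(x)}(q_x^{1/2})
=\str\Bigl(w\Bigm|\bigotimes_{y\in J_b}K_{\lambda(y)\mu(y)}\Bigr).
\]
Hence $h_\cV$ is the eigenvalue of an operator
$\sum_{b\in(B'')^w}\str(w\mid\cA_b)\sT_b$. In this sum, $\cA$ is a graded
mixed $W$-sheaf on a $W$-variety $B''$ that carries a family of labelled
finite subsets of $Y$, and $\sT_b$ sums over the modifications of the type
given by $b$.

It suffices to treat a product of $r$ such operators. Choose a sufficiently
ample $W$-invariant divisor $\mathfrak a$ on $\bar Y$. Let $\tilde\Omega$
classify the pairs $(\cE,e)$ over $\bar k$ that satisfy the conditions
defining $\Omega_w$, together with a basis of the sections of
$\cE(\mathfrak a)$ on each component. By the Quot construction, $\tilde\Omega$
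is a $W$-variety. The group $\mathbb G$ of changes of basis is a product of
general linear groups, and the groupoid of pairs in $\Omega_w$ is
$[\tilde\Omega^w/\mathbb G^w]$. This gives the bound on $|\Omega_w|$.

Let $\mathcal Z$ classify a point of $\tilde\Omega$, points $b_1,\dots,b_r$ of
the $r$ parameter varieties, a chain of modifications
$\cE=\cE_0,\cE_1,\dots,\cE_r$ of types $b_1,\dots,b_r$, and an isomorphism
$\cE_r\to\cE_0$ respecting $e$. It is a $W$-variety, being built from locally
closed parts of Quot schemes and an Isom scheme. The diagonal entry of
$\sT_{b_1}\cdots\sT_{b_r}$ at $(\cE,e)$ is the number of rational chains
equipped with such an isomorphism, divided by $|\Aut(\cE,e)|$. So the trace is
\[
\frac1{|\mathbb G^w|}\sum_{\mathcal Z^w}\ \prod_{i=1}^r\str(w\mid\cA_{i,b_i}).
\]
The sum lies in $\cR(W)$ by \eqref{eq:GL}, and $1/|\mathbb G^w|$ lies in
$\widehat\cR(W)$.
\end{proof}

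\subsection{Approximating characteristic functions}

Let $\widehat\cM$ be the ring of functions on $\Sigma$ that, for every $A$,
are uniformly within $O(Q^{-A})$ of an element of $\cM$. Call
$\Theta\subset\Sigma$ \term{isolated} if $\one_\Theta\in\widehat\cM$. The
isolated sets form a Boolean algebra.

To show that $\Theta$ is isolated, it is enough to find $h\in\widehat\cM$ with
$h-\one_\Theta=O(Q^{-\epsilon})$ for one $\epsilon>0$. Indeed, replacing $h$
by $3h^2-2h^3$ doubles $\epsilon$. We say that $\alpha\in\C$ has \emph{weight}
$i$ if $|\alpha|^2=Q^i$.

\begin{lemma}\label{lem:weights}
Let $\Theta$ be isolated, and $d\in\Z$. Suppose that to each point of $\Theta$
is attached a function
\[
\prod_i(1-\alpha_it)\Big/\prod_j(1-\beta_jt)=\sum_rc_rt^r
\]
with a bounded number of factors, and that each $c_r$ is the restriction of an
element of $\cM$. Assume that:
\begin{enumerate}
\item each $\beta_j$ has weight at most $d-1$;
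\item each $\alpha_i$ has weight at least $d+1$, equal to $d$, or at most
$d-1$;
\item the number $a$ and the total weight $b\in\Z$ of the $\alpha_i$ of weight
at least $d+1$ are constant on $\Theta$.
\end{enumerate}
Let $\nu$ be the number of $\alpha_i$ of weight $d$. Then the level sets of
$\nu$ in $\Theta$ are isolated.
\end{lemma}

\begin{proof}
Expand $c_{a+r}$ into monomials in the $\alpha_i$ and $\beta_j$. A product of
all $a$ large roots and $r$ distinct roots of weight $d$ has weight $b+rd$.
Every other monomial has weight at most $b+rd-1$. So the function
$Q^{-b-rd}|c_{a+r}|^2$ is $1+O(Q^{-1/2})$ where $\nu=r$, and is $O(Q^{-1})$
where $\nu<r$. If $\{\nu\le r\}$ is isolated, we multiply by its
characteristic function and find that $\{\nu=r\}$ is isolated. Now use
descending induction on $r$.
\end{proof}

Suppose in particular that there are no $\beta_j$, and that all weights are
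integers in a bounded range. Descending induction on $d$ then shows that the
multiset of weights has isolated level sets.

\subsection{Proof of Theorem \ref{thm:linear}}\label{sub:linear}

By Propositions~\ref{prop:spectral} and~\ref{prop:geometric}, it suffices to
show that $\Theta^S=\bigcup_w\Theta_w^S$ is isolated.

\subsubsection{Purity}
Let $B$ be a finite $W$-stable subset of $Y$ that meets every component. Apply
Lemma~\ref{lem:weights} to the polynomial $L(B_w,\cF,t)^{-1}$, whose weights
are bounded integers. We find that the set $\Theta_0$ where $\cF$ is
$\iota$-pure of weight $0$ is isolated. We work inside $\Theta_0$ from now on.

The sheaves below have bounded rank and bounded ramification. So their Betti
numbers are bounded, by the Grothendieck--Ogg--Shafarevich and K\"unneth
formulas.

\subsubsection{Tests}
Fix a test, and write $v(F)$ for its value. We may assume that it is defined
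over $k_{\deg z}$. Inducing from $\langle z\rangle$ to $W$ gives a
construction on a finite disjoint union $\bigsqcup C_i$ of conjugates of $C$.
The external tensor square gives one on $\bigsqcup C_i\times C_i$.

Let $B$ be either of these varieties, and $e=\dim B$. The sheaf $\cV(\cF)$ is
lisse on $B$, geometrically semisimple, and $\iota$-pure of weight $0$. So
$H^{2e}_c(B,\cV(\cF))$ has weight $2e$ and the same dimension as $H^0$. The
other $H^i_c$ have weights at most $2e-1$ \cite[3.3]{WII}. Apply
Lemma~\ref{lem:weights} to $L(B_w,\cV(\cF),t)^{-1}$, with $d=2e$ and $a=0$. It
shows that $\sum v_i$ and $\sum v_i^2$ have isolated level sets, where the
$v_i$ are the values of $v$ at the $W$-translates of $\cF$.

For a given integer $v_0$, the set where $\sum(v_i-v_0)^2=0$ is therefore
isolated. Since $S$ is $W$-stable, it makes no difference to impose each of
its defining conditions on all the translates. Irreducibility on a component
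is also such a condition, namely $\dim H^0(\End F)=1$.

\subsubsection{Local monodromy}
Put $\langle F,F'\rangle=\sum_{y\in\bar Y\setminus Y}\dim\Hom_{I_y}(F,F')$. A
quasi-unipotent representation of $I_y$ is a sum of blocks $\rho\otimes u_i$,
with $\rho$ irreducible of finite image and $u_i$ a unipotent Jordan block of
size $i$. Let $m_F(y,\rho,j)$ be the number of blocks $\rho\otimes u_i$ of $F$
at $y$ with $i\ge j$. Since $\dim\Hom(u_i,u_{i'})=\min(i,i')$, the number
$\langle F,F'\rangle$ is the dot product of $m_F$ and $m_{F'}$. So $\cF$ has
the local monodromy of $F_0$ if and only if
\begin{equation}\label{eq:local}
\langle\cF,\cF\rangle=\langle\cF,F_0\rangle=\langle F_0,F_0\rangle.
\end{equation}

Choose an Artin--Schreier sheaf of rank one that is unramified along
$\bar Y\setminus Y$ and is ramified somewhere on each component. Give it, and
also $F_0$, a $\langle z\rangle$-equivariant structure that is pure of weight
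$0$; for $F_0$ this is possible by (A1). Summing over
$W/\langle z\rangle$ gives $W$-sheaves $\cL$ and $\cG$, respectively. Put
$r=[W:\langle z\rangle]$. Then $\cL$ has rank $r$ and is lisse on a dense
$W$-stable open subset $Y'\subset Y$, while
$\langle\cF,\cG\rangle=r\langle\cF,F_0\rangle$.

Let $\cA$ be $\cF^\vee\otimes\cF$ or $\cF^\vee\otimes\cG$. It is lisse on $Y$,
so $\cA\otimes\cL$ has no geometric invariants or coinvariants. Its
$L$-function on $Y'$ is thus the characteristic polynomial on $H^1_c$, and
there is an exact sequence
\[
0\to\bigoplus_{y\in\bar Y\setminus Y'}(\cA\otimes\cL)^{I_y}
\to H^1_c(Y',\cA\otimes\cL)\to H^1(\bar Y,j_*(\cA\otimes\cL))\to0.
\]
The last term has weight $1$, and the first has bounded integer weights that
are at most $0$ \cite[3.2.3, 1.8.4]{WII}. By Lemma~\ref{lem:weights}, the
dimension of the first term has isolated level sets. That dimension is
$r\sum_{y\notin Y}\dim\cA^{I_y}$ plus a constant. So \eqref{eq:local} defines
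an isolated set, and $\Theta^S$ is isolated.
\qed

\section{The parameterization of $G$-local systems}\label{sec:param}

If $U$ is projective, we remove a closed point of $U_0$ and prescribe trivial
monodromy there. So we may assume that $U$ is affine. Then $H^2(\Pi,M)=0$ for
every finite $\Pi$-module $M$. Consequently, continuous cocycles of $\Pi$ lift
through central isogenies of algebraic groups over $\overline\Q_\ell$.

\subsection{Dense cocycles in a simply connected group}\label{sub:dense}

Let $\tilde D$ be a simply connected semisimple group with a pinning. Let $T$
be its maximal torus and $\tilde Z$ its centre, and identify $\Out(\tilde D)$
with the group of pinned automorphisms. Let $\Pi$ act on $\tilde D$ through a
continuous homomorphism $a:\Pi\to\Out(\tilde D)$. A cocycle
$c:\Pi\to\tilde D$ is \term{dense} if $c(\ker a)$ is Zariski dense.

Let $\Pi'\subset\ker a$ be open in $\Pi$ and normal in $\cW$. Let
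$\cC\subset H^1(\Pi,\tilde D)$ be the set of dense classes for which all the
groups $c(I_y\cap\Pi')$ are unipotent. Let $\Delta\subset H^1(\Pi,\tilde Z)$
be the group of classes that are trivial on all the $I_y\cap\Pi'$. It is
finite, and it acts on $\cC$ by multiplication.

The pairs $(w,\theta)\in\cW\times\Out(\tilde D)$ that satisfy
$\theta a(x)\theta^{-1}=a(wxw^{-1})$ for all $x\in\Pi$ act on cocycles: they
send $c$ to $x\mapsto\theta(c(w^{-1}xw))$. Let $W_a$ be the quotient of this
group of pairs by the graph of $a$. It is a graded group, and
$\Delta\rtimes W_a$ acts on $\cC$.

For a simple root $\alpha$, let $\omega_\alpha$ be the corresponding
fundamental weight. The weight $\nu_\alpha=2\omega_\alpha-\alpha$ is dominant.
Let $\Lambda$ be a finite, $\Out(\tilde D)$-stable set of dominant weights
that contains all the $\omega_\alpha$ and $\nu_\alpha$. Fix highest weight
vectors $v_\lambda\in V_\lambda$. Then $\tilde D\rtimes\Out(\tilde D)$ acts on
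$\bigoplus_{\lambda\in\Lambda}V_\lambda$, with
$\theta v_\lambda=v_{\theta\lambda}$.

Let $Y_\Lambda\to U$ be the cover given by the $\Pi$-set $\Lambda$. A lisse
sheaf $F$ on it is a $\Pi$-equivariant family of spaces $F_\lambda$;
equivalently, it is a representation $F_\lambda$ of the stabilizer
$\Pi_\lambda$ for one $\lambda$ in each orbit. A cocycle $c$ defines such a
sheaf $F(c)$, in which $x$ acts on $\bigoplus V_\lambda$ by $c(x)a(x)$.

\begin{proposition}\label{prop:dense}
Partition $\cC$ according to the local monodromy of $F(c)$. There are finitely
many parts, $\Delta\rtimes W_a$ permutes them, and each is admissible for its
stabilizer.
\end{proposition}

\begin{proof}
The first two assertions follow from the definition of $\cC$ and from the
formula $F(bc)_\lambda=F(c)_\lambda\otimes\lambda(b)$ for $b\in\Delta$.

The character groups of $T$ and $T_{\rm ad}=T/\tilde Z$ have bases permuted by
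$\Pi$, namely the $\omega_\alpha$ and the $\alpha$. By Shapiro's lemma, a
class $\eta\in H^1(\Pi,T)$ is determined by the characters
$\omega_\alpha(\eta)$ of the stabilizers $\Pi_\alpha$. Likewise, its image in
$H^1(\Pi,T_{\rm ad})$ is determined by the characters $\alpha(\eta)$. The
group $T_{\rm ad}^\Pi$ is connected, so $T^\Pi$ maps onto it. Hence the
sequence
\begin{equation}\label{eq:tori}
1\to H^1(\Pi,\tilde Z)\to H^1(\Pi,T)\to H^1(\Pi,T_{\rm ad})
\end{equation}
is exact. Note also that the normalizer of $\tilde D$ in $\GL_\Lambda$ is
$\tilde D\cdot Z(\GL_\Lambda)$, because an automorphism that fixes every
fundamental representation is inner.

\emph{The map $c\mapsto F(c)$ is injective on dense classes.} Suppose that
$F(c)\cong F(c')$. By the description of the normalizer, we may assume that
$c=c'$ on $\ker a$. By density, $c'=bc$ for a cocycle $b$ in $\tilde Z$. Each
$F(c)_\lambda$ stays irreducible on open subgroups, so it is not isomorphic to
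a non-trivial twist of itself. Thus $\lambda(b)=1$ on $\Pi_\lambda$ for all
$\lambda\in\Lambda$, and $b$ is a coboundary by \eqref{eq:tori}.

\emph{Its image is defined by tests.} For
$\lambda=\sum n_\alpha\omega_\alpha$, put
$\mathsf P_\lambda(F)=\bigotimes_\alpha F_{\omega_\alpha}^{\otimes n_\alpha}$.
This is a representation of $\Pi_\lambda$, which may permute the factors.
Consider the following conditions on $F\in\Irr(Y_\Lambda)$, where
$\dim F_\lambda=\dim V_\lambda$:
\begin{enumerate}
\item[(i)] the Zariski closure of the image of $\ker a$ in $\GL_\Lambda$ is
conjugate to $\tilde D$;
\item[(ii)] $\dim\Hom_{\Pi_\lambda}(F_\lambda,\mathsf P_\lambda(F))=1$ for all
$\lambda\in\Lambda$;
\item[(iii)]
$\dim\Hom_{\Pi_\alpha}(F_{\nu_\alpha},\bigwedge^2F_{\omega_\alpha})=1$ for all
simple $\alpha$.
\end{enumerate}
They prescribe the values of finitely many tests; for (i) this is
Lemma~\ref{lem:recog}. The representation $V_\lambda$ occurs once in
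$\bigotimes V_{\omega_\alpha}^{\otimes n_\alpha}$, with highest vector
$\bigotimes v_{\omega_\alpha}^{\otimes n_\alpha}$. Similarly, $V_{\nu_\alpha}$
occurs once in $\bigwedge^2V_{\omega_\alpha}$, with highest vector
$v_{\omega_\alpha}\wedge X_{-\alpha}v_{\omega_\alpha}$, where $X_{-\alpha}$
comes from the pinning. These vectors are fixed by $a(\Pi_\lambda)$ and by
$a(\Pi_\alpha)$, respectively. So $F(c)$ satisfies (i)--(iii) for dense $c$.
Moreover, the two Hom spaces become zero if we twist the target by a
non-trivial character, since a line stable under $\tilde D$ is fixed by it.

Conversely, let $F$ satisfy (i)--(iii). Identify $F_\lambda$ with $V_\lambda$
so that the closure in (i) is $\tilde D$. If $x\in\Pi$ acts by $\rho(x)$, then
$\rho(x)a(x)^{-1}$ normalizes $\tilde D$ in $\GL_\Lambda$. Its image in
$\tilde D/\tilde Z$ is a cocycle, which we lift to a dense cocycle $c$. Then
$\rho(x)=\chi(x)c(x)a(x)$, for a cocycle $\chi=(\chi_\lambda)$ with values in
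$Z(\GL_\Lambda)$. Define a cocycle $\eta$ in $T$ by
$\omega_\alpha(\eta)=\chi_{\omega_\alpha}$.

Now $\mathsf P_\lambda(F)=\mathsf P_\lambda(F(c))\otimes\lambda(\eta)$. So (ii)
gives $\chi_\lambda=\lambda(\eta)$ on $\Pi_\lambda$, and then (iii) gives
$\alpha(\eta)=1$ on $\Pi_\alpha$. By \eqref{eq:tori}, $\eta$ is cohomologous
to a cocycle $b$ in $\tilde Z$. Hence $F\cong F(bc)$.

\emph{Twisting becomes a permutation.} Put $Y=\Delta\times Y_\Lambda$. The
group $W_a$ acts on both factors, and $\Delta$ acts by translation on the
first. So $Y$ is a $(\Delta\rtimes W_a)$-curve. The map
$c\mapsto(F(b^{-1}c))_{b\in\Delta}$ is an equivariant injection of $\cC$ into
$\Irr(Y)$. The image of a part consists of the families $(F^b)_{b\in\Delta}$
that have the prescribed local monodromy, for which $F^1$ satisfies (i)--(iii),
and for which $F^b_\lambda\otimes\lambda(b)\cong F^1_\lambda$ for all $b$ and
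$\lambda$. The last condition is again given by tests. So
Theorem~\ref{thm:linear} applies.
\end{proof}

\subsection{Shapes}

Let $\cS$ be as in Theorem~\ref{thm:main}. Until the end of
Section~\ref{sub:split}, $\sigma$ ranges over the homomorphisms that represent
periodic points of $\cS$; we may assume that there is at least one. Such a
$\sigma$ extends to the Weil group over some $k_m$. So the identity component
$D_\sigma$ of its monodromy group is semisimple \cite[1.3.9]{WII}.

We use two standard rigidity facts. There are only finitely many conjugacy
classes of connected semisimple subgroups of $G$ \cite{Ri}. There are only
finitely many conjugacy classes of homomorphisms from a given finite group to
a given complex linear algebraic group.

\begin{lemma}\label{lem:cover}
There is an open subgroup $\Pi_1\subset\Pi$, normal in $\cW$, such that for
every $\sigma$ the groups $\sigma(I_y\cap\Pi_1)$ are unipotent, and
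$\sigma(\Pi_1)\subset D_\sigma T_\sigma$ for some maximal torus $T_\sigma$ of
$Z_G(D_\sigma)^\circ$.
\end{lemma}

\begin{proof}
Fix one $\sigma_0$ and a faithful representation $V$. Choose an open normal
subgroup $\Pi_0$ on which $V\circ\sigma_0$ is so close to $1$ that no
eigenvalue is a non-trivial root of unity. Then $\sigma_0(I_y\cap\Pi_0)$ is
unipotent. So is $\sigma(I_y\cap\Pi_0)$ for every $\sigma$, since all have
type $R$. Thus every $\sigma$ is tame on $\Pi_0$, and they all factor through
one topologically finitely generated quotient of $\Pi$.

Put $D=D_\sigma$ and $M=Z_G(D)^\circ$. The index of $DM$ in $N_G(D)$ is
bounded, and the image of $\sigma(\Pi)\cap DM$ in $DM/D$ is finite. By
Jordan's theorem, this image has an abelian subgroup of bounded index. That
subgroup normalizes a maximal torus \cite{BS}. Hence $\sigma$ maps an open
subgroup of bounded index into some $DT_\sigma$. A finitely generated
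profinite group has only finitely many open subgroups of bounded index. We
take $\Pi_1$ inside their intersection and inside $\Pi_0$.
\end{proof}

Put $M_\sigma=Z_G(\sigma(\Pi_1))^\circ$. This is a reductive subgroup of
$Z_G(D_\sigma)^\circ$ that contains $T_\sigma$. So
$\sigma(\Pi_1)\subset D_\sigma Z(M_\sigma)$.

\begin{definition}
The \term{shape} of $\sigma$ is the triple $(D,M,\bar\sigma)$, where
$D=D_\sigma$, $M=M_\sigma$, and $\bar\sigma:\Pi/\Pi_1\to N/L$ is induced by
$\sigma$. Here
\[
N=N_G(D)\cap N_G(M),\qquad Z=Z(D)Z(M),\qquad L=DZ.
\]
\end{definition}

The group $Z$ is diagonalizable, and it is the centre of $L$. There are only
finitely many $G$-conjugacy classes of shapes. This follows from the two
rigidity facts, because $M$ has maximal rank in $Z_G(D)^\circ$.

\subsection{The parameter space for one shape}\label{sub:split}

Fix a shape $(D,M,\bar\sigma)$ and a pinning of $D$. Let $\tilde D$ be the
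simply connected cover of $D$, and $N_0\subset N$ the stabilizer of the
pinning. Then $N_0/Z=N/L$, and $\bar\sigma$ induces a homomorphism
$a:\Pi\to\Out(\tilde D)$.

Let $\sigma$ have this shape. Conjugation by $\sigma(x)$ acts on $D$ as an
inner automorphism times $a(x)$. The inner parts form a cocycle, which lifts
to a dense cocycle $c$ in $\tilde D$. Suppressing the map $\tilde D\to D$, we
get
\[
\sigma=c\,\tau,
\]
where $\tau:\Pi\to N_0$ is a homomorphism that lifts $\bar\sigma$. Its image
is finite, because $D_\sigma=D$. We have to control the ramification of $c$
uniformly.

\begin{lemma}\label{lem:lift}
There is an open subgroup $\Pi'\subset\Pi_1$, normal in $\cW$, such that every
$\sigma$ of the given shape has a factorization as above in which
$c(I_y\cap\Pi')$ is unipotent and $\tau(I_y\cap\Pi')=1$ for all $y$.
\end{lemma}

\begin{proof}
Put $I_y'=I_y\cap\Pi_1$. On $I_y'$, the homomorphism $\sigma$ has a unique
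unipotent lift $u_y$ to $\tilde D$. So $c=\chi_yu_y$ there, with
$\chi_y\in\Hom(I'_y,\tilde Z)^{I_y}$. By changing the lift $c$, we can
multiply $(\chi_y)$ by any element in the image of
\[
H^1(U,\tilde Z)\to\bigoplus_yH^1(I_y,\tilde Z)
\to\bigoplus_y\Hom(I'_y,\tilde Z)^{I_y}.
\]
The cokernels of these two maps embed in the finite groups $H^2_c(U,\tilde Z)$
and $\bigoplus_yH^2(I_y/I'_y,\tilde Z)$. So there are finitely many lifts
$c_1,\dots,c_r$, of various $\sigma$, such that every $\sigma$ has a lift with
the same $(\chi_y)$ as some $c_i$.

Choose $\Pi'$ so small that, in a faithful representation of $\tilde D$, no
element of any $c_i(\Pi')$ has a non-trivial root of unity as an eigenvalue.
Then the $\chi_y$ in question are trivial on $I_y\cap\Pi'$, which gives both
assertions.
\end{proof}

Define $\cC$ and $\Delta$ as in Section~\ref{sub:dense}, using this $\Pi'$.
Let $\Xi$ be the set of $Z$-conjugacy classes of continuous lifts
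$\tau:\Pi\to N_0$ of $\bar\sigma$ that have finite image and are trivial on
all the $I_y\cap\Pi'$. We let $b\in\Delta$ act on $\cC\times\Xi$ by
$(c,\tau)\mapsto(bc,b^{-1}\tau)$.

For any $(c,\tau)\in\cC\times\Xi$, the monodromy group of $c\tau$ is
$D\cdot\tau(\Pi)$. Let $\Psi_0$ be the set of weights of $Z$ on
$\operatorname{Lie}Z_G(D)/\operatorname{Lie}M$. The connected centralizer of
$c\tau(\Pi_1)$ is $M$ if and only if
\begin{equation}\label{eq:generic}
\beta\circ\tau|_{\Pi_1}\ne1\qquad\text{for all }\beta\in\Psi_0.
\end{equation}
Let $\cT$ be the set of $(c,\tau)\in\cC\times\Xi$ that satisfy
\eqref{eq:generic} and for which $c\tau$ lies in $\cS$.

Next we describe the symmetries. The group $\cW\times G$ acts on homomorphisms
and on shapes. Let $\cP\subset\cW\times N_0$ be the stabilizer of our shape
and pinning. It acts on $\cC$, $\Xi$ and $\Delta$. It has the normal subgroups
\[
\cP_1=\{(x,g)\in\Pi\times N_0: gZ=\bar\sigma(x)\},\qquad
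\cP_2=\cP\cap G,
\]
and $\cP_1\cP_2$ is its subgroup of degree $0$.

The group $\cP_1$ acts trivially on $\cC$, $\Xi$ and $\Delta$. So does the
identity component $\cP_2^\circ$. Indeed, it centralizes $D$ and $Z$. For
$g\in\cP_2^\circ$, the map $x\mapsto g\tau(x)g^{-1}\tau(x)^{-1}$ is thus a
cocycle of $\Pi/\Pi_1$ in $Z$, which depends algebraically on $g$. Its class
in the finite group $H^1(\Pi/\Pi_1,Z)$ is therefore trivial. Put
\[
W=\Delta\rtimes\bigl(\cP/\cP_1\cP_2^\circ\bigr).
\]
This is a graded group. It acts on $\cT$, and it acts on $\cC$ through
$\Delta\rtimes W_a$. The subgroup $\deg W\subset\Z$ is the stabilizer of the
conjugacy class of our shape.

\begin{proposition}\label{prop:param}
The map $(c,\tau)\mapsto c\tau$ induces a $(\deg W)$-equivariant bijection
from the periodic points of $\cT/W^0$ to the periodic points of $\cS$ whose
shape is conjugate to $(D,M,\bar\sigma)$.
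\end{proposition}

\begin{proof}
The map is equivariant. By Lemma~\ref{lem:lift}, its image contains all the
points of $\cS$ in question. So it is enough to show that it is injective on
$\cT/W^0$.

Suppose that $c\tau$ and $c'\tau'$ are conjugate. A conjugating element
stabilizes the shape, so it lies in $D\cP_2$. After acting by $\cP_2$ and
changing $c'$ within its class, we may assume that $c\tau=c'\tau'$. Then
$c'=bc$ and $\tau'=b^{-1}\tau$ for a cocycle $b$ in $\tilde Z$. Both $c$ and
$c'$ are unipotent on $I_y\cap\Pi'$, so $b$ is trivial there. Thus
$b\in\Delta$.
\end{proof}

\subsection{The factor with finite monodromy}

Partition the elements of $\Xi$ that satisfy \eqref{eq:generic} according to
the $Z$-conjugacy classes of the restrictions $\tau|_{I_y}$.

\begin{proposition}\label{prop:finite}
There are finitely many parts, $W$ permutes them, and each is admissible for
its stabilizer. Only finitely many $\tau\in\Xi$ have image of a given order.
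\end{proposition}

\begin{proof}
Give $Z$ the discrete topology. Then $\Xi$ is a torsor under the group
$A\subset H^1(\Pi,Z)$ of classes that are trivial on all the $I_y\cap\Pi'$.
Let $X'$ be the projective curve corresponding to $\Pi'$. The restriction map
\[
A\to\Hom(\pi_1(X'),Z)^\Pi
\]
has finite kernel and cokernel, because $H^i(\Pi/\Pi',Z)$ is finite for
$i=1,2$. Since $\pi_1(X')$ is finitely generated, the last assertion follows.
The groups $H^1(I_y/(I_y\cap\Pi'),Z)$ are finite as well. So fixing the
$\tau|_{I_y}$ selects a coset $\Xi'$ of a subgroup of finite index in $A$.

For a $\Pi$-stable subset $\Psi\subset\Psi_0$, let $\Xi'_\Psi$ be the set of
$\tau\in\Xi'$ with $\beta\circ\tau|_{\Pi_1}=1$ for all $\beta\in\Psi$. We
claim that it is admissible for the stabilizer $W'$ of $(\Xi',\Psi)$. Granting
this, descending induction on $\Psi$ and Lemma~\ref{lem:adm} show the same for
the set where \emph{exactly} the $\beta\in\Psi$ are trivial. The case
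$\Psi=\emptyset$ is the proposition.

If $\Xi'_\Psi$ is non-empty, then it is a torsor under a subgroup
$A'\subset A$. Put $Z'=\bigcap_{\beta\in\Psi}\ker\beta$. For an abelian
variety $P$, put $\mathrm T(P)=\varprojlim_rP[r](\bar k)$, where $r$ runs over
all positive integers. We have $\pi_1(X')^{\rm ab}=\mathrm T(\Jac X')$. So, up
to finite kernel and cokernel, $A'$ is the Pontryagin dual of
\[
\bigl(\mathrm T(\Jac X')\otimes X^*(Z')\bigr)_\Pi .
\]
Let $P$ be the largest quotient of the abelian variety
$\Jac X'\otimes X^*({Z'}^\circ)$ on which $\Pi$ acts trivially. It is a
$W'$-variety, and the displayed group maps to $\mathrm T(P)$ with finite
kernel and cokernel.

It follows that the maximal divisible subgroup $A''$ of $A'$ has finite index.
Let $w\in W'$ have positive degree. On $\mathrm T(P)$, the map $w-1$ is
injective, with cokernel of order $|P^w|$. The ratio of the orders of the
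kernel and cokernel of $w-1$ is unaffected by finite groups. So $w-1$ is
surjective on the divisible group $A''$, with kernel of order $|P^w|$. Each
$w$-stable orbit of $A''$ thus contains exactly $|P^w|$ fixed points, and
\[
|(\Xi'_\Psi)^w|=|P^w|\cdot|(\Xi'_\Psi/A'')^w| .
\]
Both factors lie in $\cR(W')$, which proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sub:main}

\subsubsection{The local type}
We keep the shape fixed. A homomorphism $I_y\to G$ that is unipotent on
$I_y\cap\Pi'$ is given by a nilpotent element, together with a homomorphism
from the finite group $I_y/(I_y\cap\Pi')$ to its centralizer. So there are
finitely many such homomorphisms up to conjugacy. Finitely many
representations $V$ of $G$ therefore suffice to decide whether $c\tau$ has
type $R$. Choose the set $\Lambda$ of Section~\ref{sub:dense} so that it
contains the highest weights of $\tilde D$ in all these $V$. Then
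\[
V\circ(c\tau)=\bigoplus_{\lambda\in\Lambda}
F(c)_\lambda\otimes\Hom_{\tilde D}(V_\lambda,V),
\]
where $x\in\Pi$ acts on the second factors by $f\mapsto\tau(x)fa(x)^{-1}$. The
restriction of this representation to $I_y$ is determined by the local
monodromy of $F(c)$ above $y$ and by the $Z$-conjugacy class of $\tau|_{I_y}$.

\subsubsection{Completing the proof}
In case (a), we have just shown that $\cT$ is a finite disjoint union of
products $\cC_i\times\Xi_j$, where $\cC_i$ and $\Xi_j$ are parts as in
Propositions~\ref{prop:dense} and~\ref{prop:finite}. The group $W$ permutes
these products, so $\cT$ is admissible by Lemma~\ref{lem:adm}.

In case (b), note that $Z_G(\sigma)^\circ$ is the identity component of the
fixed points of $\sigma(\Pi)$ in $M$. Since $L$ centralizes $M$, it depends
only on the shape. So $\cT$ is given by the same conditions as in case (a).

In case (c), we add the condition that $D\cdot\tau(\Pi)$ is conjugate to $H$.
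It is $W$-invariant, involves only $\tau$, and bounds $|\tau(\Pi)|$ by
$|\pi_0(H)|\,|Z(D)|$. So it replaces each $\Xi_j$ by a finite set, and $\cT$
is again admissible.

In every case, $\cT/W^0$ is admissible by Lemma~\ref{lem:adm}(2). Frobenius
permutes the finitely many classes of shapes. By Proposition~\ref{prop:param}
and Lemma~\ref{lem:adm}(1), $\cS$ is an admissible $\Z$-set.
Lemma~\ref{lem:borel} now gives the theorem.
\qed

\subsubsection{Proof of Corollary \ref{cor:jac}}
The group $\Hom(\pi_1(X),Z(G)^\circ)^{\varphi^m}$ has order
$j(m)=|\Jac(X)(k_m)|^{\dim Z(G)}$, and it acts on $\cS^{\varphi^m}$ by
twisting. Projection to $G/G_{\rm der}$ shows that each stabilizer lies in the
finite group $\Hom(\pi_1(X),Z(G)^\circ\cap G_{\rm der})$. Let $d$ be the order
of that group. Then $|\cS^{\varphi^m}|/j(m)$ takes values in $d^{-1}\Z$, and
it lies in $\widehat\cR(\Z)$. By Lemma~\ref{lem:borel}, it agrees for large
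$m$ with a function $g$ of Lefschetz type. The two exponential sums
$|\cS^{\varphi^m}|$ and $j(m)g(m)$ agree for all large $m$, hence for all $m$.
\qed

\section{Concluding remarks and future questions}

\subsection{Toward conjugacy classes of wild inertia}
By Remark~\ref{rem:tame}, Theorem~\ref{thm:main} is complete in the tame
setting of Deligne's conjecture. For a wild $R_y$, one type may comprise
several conjugacy classes in $G$, for the reason studied in \cite{La}. We have
then counted their union, and we have not shown that each class separately
gives a function of Lefschetz type.

\subsection{Toward explicit formulas}
The proof does not identify the $a_i$ or the $\alpha_i$. It does give a
dichotomy for every monodromy group $H$ and type $R$. Suppose that $\cS$ has a
periodic point, and take the $\alpha_i$ distinct and the $a_i$ non-zero. If
$e$ is the largest weight among the $\alpha_i$, then
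$\limsup|\cS^{\varphi^m}|q^{-me/2}$ is positive and finite. So either $\cS$
has only finitely many periodic points, or $|\cS^{\varphi^m}|\gg q^{m/2}$ for
infinitely many $m$. It would be interesting to determine $e$, and to compare
$\sum a_i$ with the Euler characteristic of a complex character variety.

\subsection{Future questions}
One can ask for the same counting law on a smooth projective variety of higher
dimension. Restriction to an ample curve embeds its local systems among those
considered here. We do not know whether the image is an isolated set.

\end{document}
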